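\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}
\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cI{\mathcal I}
\def\cL{\mathcal L}\def\cP{\mathcal P}\def\cQ{\mathcal Q}\def\cS{\mathcal S}
\def\cT{\mathcal T}\def\cU{\mathcal U}\def\cV{\mathcal V}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\R{\mathbb R}\def\C{\mathbb C}
\def\PP{\mathbb P}\def\E{\mathbb E}
\def\va{\mathbf a}\def\vb{\mathbf b}\def\vc{\mathbf c}
\def\vr{\mathbf r}\def\vt{\mathbf t}\def\vx{\mathbf x}
\def\vi{\boldsymbol\iota}
\def\card{\sharp\,}
\newcommand{\nrm}[1]{\|#1\|_{(\ell)}}

\begin{document}

\title[Iterated sums and products in number fields]
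{The Erd\H os--Szemer\'edi conjecture for iterated sums and products
in number fields of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a set of $N$ elements of a number field of degree at most $d$ has at least $c(d,k,\varepsilon)N^{k-\varepsilon}$ distinct $k$-fold sums or $k$-fold products. For sets of integers this is the conjecture of P.~Erd\H os and E.~Szemer\'edi (1983), for every $k\ge2$. Some restriction on the degree is necessary, by the construction of T.~F.~Bloom, W.~Sawin, C.~Schildkraut and D.~Zhelezov (2026).

The result follows from an essentially optimal sum-product bound for three different sets. The only deep ingredient is Vojta's height inequality, which we quote from a recent preprint of OpenAI (2026).
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Set-up}
For finite subsets $\cA,\cB$ of a field, we write $\cA+\cB$ and $\cA\cB$ for their sumset and product set, and $k\cA$ and $\cA^{(k)}$ for the $k$-fold sumset and product set of $\cA$. Erd\H os and Szemer\'edi~\cite{ES} conjectured that for any $k\ge2$ and $\varepsilon>0$, every set $\cA\subseteq\Z$ of cardinality $\card\cA=N$ satisfies
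\begin{equation}\label{eq:ES}
\max\left\{\card(k\cA),\ \card\cA^{(k)}\right\}\gg N^{k-\varepsilon}.
\end{equation}

For $k=2$, Elekes~\cite{El} obtained the exponent $5/4$ and Solymosi~\cite{Sol} any exponent below $4/3$. Several small improvements have followed, see~\cite{Cush} and the references there. Bourgain and Chang~\cite{BC1,BC2} proved that the exponent tends to infinity with $k$, both for integers and for algebraic numbers of bounded degree. For integers, P\'alv\"olgyi and Zhelezov~\cite{PZ} obtained an exponent of order $\log k/\log\log k$.

More is known when all elements of $\cA$ have few prime factors. In this case Hanson, Rudnev, Shkredov and Zhelezov~\cite{HRSZ} reached $5/3-\varepsilon$ for $k=2$. Agrawal, Bloom and Petridis~\cite{ABP} improved this to $12/7-\varepsilon$ and obtained $(2k+1)/3-\varepsilon$ for general $k$.

On the other hand, Bloom, Sawin, Schildkraut and Zhelezov~\cite{BSSZ} have shown that~\eqref{eq:ES} fails for real numbers, where the exponent can be $O(\log k/\log\log k)$. Their sets lie in number fields of degree of order $\log N$, and they leave open the case of fields of bounded degree. We refer to~\cite{LC,ZZW} for subsequent work in a fixed field.

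Here we establish~\eqref{eq:ES} for all $k$, uniformly over number fields of bounded degree.

Our argument uses the height inequality conjectured by Vojta~\cite{Voj}, which we state as Lemma~\ref{lem:Vojta}. Its proof is given in the preprint~\cite{OAI} of December 2026, and we take it from there without independent verification. It is applied once, in the proof of Lemma~\ref{lem:gcd}; all other tools are classical. A reader who does not wish to rely on~\cite{OAI} should regard our theorems as conditional on Lemma~\ref{lem:Vojta}.

\subsection{Sums and products}
Throughout, $K$ is a number field of degree at most $d$.

\begin{thm}\label{thm:kfold}
Let $k\ge2$ and $\varepsilon>0$. For any set $\cA\subseteq K$ of finite cardinality $N$, we have
\[
\max\left\{\card(k\cA),\ \card\cA^{(k)}\right\}\gg N^{k-\varepsilon},
\]
where the implied constant depends only on $d$, $k$ and $\varepsilon$.
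\end{thm}

We derive this from a bound in which $\cA$ is added to one arbitrary set and multiplied by another.

\begin{thm}\label{thm:asym}
Let $\varepsilon>0$. For any nonempty finite sets $\cA,\cC\subseteq K^*$ and $\cB\subseteq K$, we have
\[
\max\left\{\frac{\card(\cA+\cB)}{\card\cB},\ \frac{\card(\cA\cC)}{\card\cC}\right\}
\gg\frac{\card\cA}{(\card\cA\,\card\cB\,\card\cC)^{\varepsilon}},
\]
where the implied constant depends only on $d$ and $\varepsilon$.
\end{thm}

Both bounds are essentially optimal, see Section~\ref{sec:tight}.

\begin{cor}\label{cor:ABC}
For any $\varepsilon>0$ and any sets $\cA,\cB,\cC\subseteq K^*$ of cardinality $N$, we have
\[
\card(\cA\cC+\cB)\gg N^{2-\varepsilon}.
\]
\end{cor}

To see this, fix $c\in\cC$. The set $\cA\cC+\cB$ is at least as large as each of $\cA\cC$ and $\cA+c^{-1}\cB$, so Theorem~\ref{thm:asym} applies.

For $\cA\cA+\cA$ with $\cA\subseteq\Q$, the bound of Corollary~\ref{cor:ABC} is proved in~\cite{ABP} when all numerators and denominators have few prime factors. It is false over $\R$, see~\cite{RSW}.

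\subsection{Incidences between points and lines}\label{sec:inc}
Let $\ell\ge2$ be an integer and let $f\ge0$ be a finitely supported function on an abelian group. We put
\[
\nrm f=\Biggl(\,\sum_{u_1+\ldots+u_\ell=u_{\ell+1}+\ldots+u_{2\ell}}
f(u_1)\cdots f(u_{2\ell})\Biggr)^{1/(2\ell)}.
\]
We say that a finite subset $\cD$ of the group is {\it $(\ell,M)$-tame\/} if $\nrm\mu\ge1/M$ for every probability measure $\mu$ on $\cD$. We use this notion in both the additive group $K$ and the multiplicative group $K^*$.

A {\it configuration\/} is a nonempty finite set $\cI$ of pairs $(P,L)$, where $P=(x(P),y(P))\in K^2$ and $L$ is a line through $P$ of slope $s(L)\in K^*$. Let $V(\cI)$ be the total number of points and lines occurring in $\cI$, and let
\begin{align*}
\cD_+(\cI)&=\{x(P)-x(P'):~(P,L),(P',L)\in\cI\}\subseteq K,\\
\cD_\times(\cI)&=\{s(L)/s(L'):~(P,L),(P,L')\in\cI\}\subseteq K^*.
\end{align*}

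\begin{thm}\label{thm:inc}
For any $0<\sigma\le R$ there is $\eta>0$ with the following property. Let $\ell\ge2$ and let $N$ be sufficiently large in terms of $\sigma$, $R$, $\ell$ and $d$. If $\cI$ is a configuration with $\card\cI\le N^R$ such that $\cD_+(\cI)$ and $\cD_\times(\cI)$ are $(\ell,N^\eta)$-tame, then
\[
\card\cI<N^\sigma V(\cI).
\]
\end{thm}

The idea of the proof is as follows. Suppose that a typical point lies on lines of two kinds, with slopes of different $v$-adic sizes. Passing from $x$ to $y$ along lines of one kind, and back along lines of the other, turns a congruence for $x$ into a congruence to a higher modulus. If there are many incidences, this can be done at many places $v$ at once, and it confines the slopes to few residue classes. Vojta's inequality shows that this is impossible.

\subsection{Notation}
The symbols $U\ll V$, $V\gg U$ and $U=O(V)$ all mean that $|U|$ is at most a constant multiple of $V$. The constant may depend on the fixed parameters of the statement, but it depends on $K$ only through $d$.

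We write $h$ for the absolute logarithmic Weil height, $\Pr$ and $\E$ for probability and expectation, and $H$ and $I$ for Shannon entropy and mutual information. Inequalities between vectors are understood coordinatewise.

The quantity $\nrm f$ is the $L^{2\ell}$-norm of the Fourier transform $\widehat f$ on the compact dual group. Hence it satisfies the triangle inequality and is at most $\sum_uf(u)$. By H\"older's inequality, the sum defining $\nrm f^{2\ell}$, taken with different weights $f_1(u_1)\cdots f_{2\ell}(u_{2\ell})$, is at most $\nrm{f_1}\cdots\nrm{f_{2\ell}}$.

\section{Preliminaries}

\subsection{Places and cells}\label{sec:cells}
For a finite place $v$ of $K$, let $\ord_v$ be the valuation with value group $\Z$, let $w_v$ be the logarithm of the size of the residue field, and put $\iota_v=0$. For an infinite place $v$, given by an embedding $\phi_v:K\to\C$, put
\[
\ord_vx=-\log|\phi_v(x)|,\qquad w_v=[K_v:\R],\qquad \iota_v=1.
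\]
Then $\ord_v(x+y)\ge\min\{\ord_vx,\ord_vy\}-\iota_v$ at every place, and
\begin{equation}\label{eq:height}
\sum_vw_v|\ord_vx|=2[K:\Q]\,h(x),\qquad x\in K^*.
\end{equation}

Let $t\in\Z$. If $v$ is finite, we partition $K$ into the cosets of $\{x:\ord_vx\ge t\}$. If $v$ is infinite, we partition $K$ by pulling back a grid of half-open squares of side $e^{-t}/2$ in $\C$.

Given a finite set of places $\cQ$, we write $\ord x=(\ord_vx)_{v\in\cQ}$ and $\vi=(\iota_v)_{v\in\cQ}$. For $\vt\in\Z^\cQ$, the parts of the common refinement of the above partitions are called {\it cells of level\/} $\vt$. The cell containing $x$ is denoted by $[x]_\vt$. We need only two properties of cells:
\begin{itemize}
\item[(C1)] if $[x]_\vt=[x']_\vt$, then $\ord(x-x')\ge\vt$;
\item[(C2)] for any $x$, the set $\{x':\ord(x-x')\ge\vt-\vi\}$ meets at most $144^d$ cells of level $\vt$.
\end{itemize}

\subsection{Vojta's inequality and congruences}
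The following is~\cite[Conjecture~2.3]{Voj} with the empty divisor, and is contained in~\cite[Theorem~A]{OAI}.

\begin{lem}\label{lem:Vojta}
Let $X$ be a smooth projective variety over $\Q$ with a canonical divisor $\mathsf K_X$, let $D$ be a big divisor on $X$, and let $\varepsilon>0$ and $d\ge1$. There is a proper Zariski closed subset $Z$ of $X$ such that
\[
h_{\mathsf K_X}(\vx)\le\frac{\log|\operatorname{disc}\Q(\vx)|}{[\Q(\vx):\Q]}
+\varepsilon h_D(\vx)+O(1)
\]
for all algebraic points $\vx\in X\setminus Z$ with $[\Q(\vx):\Q]\le d$.
\end{lem}

The idea of applying this inequality on a blow-up to bound common divisors is due to Silverman~\cite{Sil2}; see also~\cite{Arcs,Torus} for recent applications to divisors and lattice points. We prove the version that we need.

For integers $T\ge r\ge3$ and $\vx\in(K^*)^T$ with distinct coordinates, let
\begin{align*}
\Phi(\vx)&=\sum_vw_v\max_{1\le i\le T}|\ord_vx_i|,\\
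\Psi_r(\vx)&=\sum_vw_v\max_{\substack{J\subseteq\{1,\ldots,T\}\\ \card J=r}}\
\min_{\substack{i,j\in J\\ i\ne j}}\ord_v^+(x_i/x_j-1),
\end{align*}
where $\ord_v^+=\max\{\ord_v,0\}$.

\begin{lem}\label{lem:gcd}
There is a nonzero polynomial $F\in\Z[X_1,\ldots,X_T]$, depending only on $T$, $r$ and $d$ and divisible by all $X_i-X_j$ with $i\ne j$, such that
\[
(r-2)\Psi_r(\vx)\le(d^2+2)\Phi(\vx)+O(1)
\]
for all $\vx\in(K^*)^T$ with $F(\vx)\ne0$.
\end{lem}

\begin{proof}
We first recall a standard fact. After blowing up the intersection of two effective Cartier divisors, their pullbacks take the form $D+D'$ and $D+D''$, where $D'$ and $D''$ are effective with disjoint supports. This persists under further blow-ups. The minimum and the maximum of the two local heights are then local heights for the coefficientwise minimum $D$ and maximum $D+D'+D''$. We refer to~\cite[Chapter~2]{BG} for local heights.

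Using this repeatedly and resolving singularities, we obtain a smooth projective variety $X$ over $\Q$, with a birational morphism to $(\PP^1)^T$, such that all $x_i$ and $x_i/x_j$ define morphisms $X\to\PP^1$ and the divisors
\[
D_1=\max_i\left((x_i)_0+(x_i)_\infty\right),\qquad
D_2=\max_{\card J=r}\ \min_{\substack{i,j\in J\\ i\ne j}}(x_i/x_j-1)_0
\]
satisfy, outside a proper closed subset,
\[
\Phi(\vx)=[K:\Q]\,h_{D_1}(\vx)+O(1),\qquad
\Psi_r(\vx)=[K:\Q]\,h_{D_2}(\vx)+O(1).
\]
The divisor $D_1$ is big, since $TD_1$ dominates the pullback of an ample divisor on $(\PP^1)^T$.

Let $\omega=\bigwedge_{i=1}^T\mathrm dx_i/x_i$. We claim that
\begin{equation}\label{eq:div}
\operatorname{div}\omega\ge(r-2)D_2-D_1.
\end{equation}
Let $E$ be a prime divisor on $X$ and let $n$ be its coefficient in $D_2$. A wedge product of logarithmic differentials $\mathrm df/f$ has at most a simple pole along $E$, and has no pole if all the functions $f$ are units along $E$. This proves~\eqref{eq:div} at $E$ when $n=0$.

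If $n\ge1$, take a set $J$ attaining the maximum at $E$ and fix $j\in J$. For $i\in J\setminus\{j\}$, the function $y_i=x_i/x_j$ is a unit along $E$, and in $\omega$ we may replace $\mathrm dx_i/x_i$ by
\[
\frac{\mathrm dy_i}{y_i}=\frac{y_i-1}{y_i}\cdot\frac{\mathrm d(y_i-1)}{y_i-1}.
\]
Hence $\omega$ has order at least $(r-1)n-1\ge(r-2)n$ along $E$, and~\eqref{eq:div} follows.

The height attached to an effective divisor is bounded below outside its support. Thus~\eqref{eq:div} and Lemma~\ref{lem:Vojta}, with $D=D_1$ and $\varepsilon=1$, give
\[
(r-2)h_{D_2}(\vx)\le2h_{D_1}(\vx)+\frac{\log|\operatorname{disc}\Q(\vx)|}{[\Q(\vx):\Q]}+O(1)
\]
outside a proper closed subset. We choose $F$ to vanish on the images of all the excluded subsets.

Finally, $\Q(\vx)$ is generated by at most $d$ of the $x_i$. Some linear combination $\alpha$ of these, with integer coefficients bounded in terms of $d$, is a primitive element. So $h(\alpha)\le d\max_ih(x_i)+O(1)$. By~\cite[Theorem~2]{Sil1} and~\eqref{eq:height}, the discriminant term is at most
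\[
2d\,h(\alpha)+\log d\le d^2\,\Phi(\vx)/[K:\Q]+O(1),
\]
which completes the proof.
\end{proof}

Suppose now that we are given integers $m_v$ and $g_v\ge0$ for all places $v$, such that the set of $v$ with $g_v\ne0$ is finite and nonempty. Put $\rho=\sum_vw_vg_v$. For $g_v\ne0$, define
\begin{equation}\label{eq:pi}
\pi(v)=\frac{w_vg_v}{\rho},\qquad u_v(\gamma)=\frac{\ord_v\gamma-m_v}{g_v},
\end{equation}
so that $\pi$ is a probability measure on these places. We say that $\gamma$ {\it agrees with $\gamma'$ at $v$\/} if
\begin{equation}\label{eq:agree}
\ord_v(\gamma/\gamma'-1)\ge g_v/2-15\iota_v.
\end{equation}

\begin{lem}\label{lem:close}
Let $\Lambda\ge1$ and $0<\delta<1$. Let $\cU\subseteq K^*$ be a finite set all of whose elements satisfy
\[
\ord_v\gamma=m_v\ \text{ whenever } g_v=0,\qquad\text{and}\qquad
\sum_v\pi(v)u_v(\gamma)^2\le\Lambda.
\]
Then for any $\gamma'\in\cU$, the number of $\gamma\in\cU$ which agree with $\gamma'$ on a set of places of $\pi$-measure at least $\delta$ is bounded in terms of $d$, $\Lambda$ and $\delta$ only.
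\end{lem}

\begin{proof}
Let $\cV$ be the set of the corresponding ratios $\gamma/\gamma'$. Each $x\in\cV$ has $\ord_vx=0$ whenever $g_v=0$, and
\[
\sum_v\pi(v)(\ord_vx/g_v)^2\le4\Lambda.
\]
Choose $T$, depending only on $d$, $\Lambda$ and $\delta$, so large that $r=\lceil\delta T/2\rceil$ satisfies
\[
(r-2)\delta/4\ge2(d^2+2)\sqrt{\Lambda T}+1.
\]
Let $F$ be as in Lemma~\ref{lem:gcd}. If $F$ vanishes on $\cV^T$, then $\card\cV\le\deg F$. So we may take $\vx\in\cV^T$ with $F(\vx)\ne0$.

By the Cauchy--Schwarz inequality,
\[
\Phi(\vx)\le\rho\Biggl(\sum_{i=1}^T\sum_v\pi(v)(\ord_vx_i/g_v)^2\Biggr)^{1/2}
\le2\rho\sqrt{\Lambda T}.
\]
The number of $x_i$ which agree with $1$ at $v$ has $\pi$-mean at least $\delta T$. It is therefore at least $r$ on a set of places of measure at least $\delta/2$.

If $x_i$ and $x_j$ both agree with $1$ at a place with $g_v\ge1$, then
\[
\ord_v^+(x_i/x_j-1)\ge g_v/2-17\iota_v.
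\]
Indeed, at a finite place $x_j$ is a unit. At an infinite place either the right-hand side is negative or $|\phi_v(x_j)|\ge1/2$. Hence $\Psi_r(\vx)\ge\delta\rho/4-17d$.

Lemma~\ref{lem:gcd} and the choice of $T$ now give $\rho=O(1)$. By~\eqref{eq:height}, every $x\in\cV$ has $h(x)\le\rho\sqrt\Lambda=O(1)$, and Northcott's theorem bounds $\card\cV$.
\end{proof}

\subsection{Repeated sums}
The next result shows that, after a small loss, all coincidences $a+b=a'+b'$ come from a tame set of differences. It rests on the monotonicity of entropy increments, which goes back to Kaimanovich and Vershik~\cite{KV}. See~\cite{CZ} for a related structure theorem in $\mathbb F_2^n$.

\begin{lem}\label{lem:tame}
For any $R,\eta>0$ there is $\ell\ge2$ such that the following holds for all sufficiently large $N$. If $\cA,\cB$ are nonempty subsets of an abelian group with $\card\cA\,\card\cB\le N^R$, then there is a set $\cE\subseteq\cA\times\cB$ with $\card\cE\ge N^{-\eta}\,\card\cA\,\card\cB$ such that
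\[
\cD=\{a-a':~(a,b),(a',b')\in\cE,\ a+b=a'+b'\}
\]
is $(\ell,N^\eta)$-tame.
\end{lem}

\begin{proof}
Let $X$ and $Y$ be independent and uniform on $\cA$ and $\cB$. Let $S_n$ be a sum of $n$ further independent copies of $X+Y$, and put
\[
\varphi(n)=I(X;X+S_n)+I(Y;Y+S_n)\in[0,R\log N].
\]
Let $J=\lceil8R/\eta\rceil$. For some $n=2^i-1$ with $0\le i<J$, we have
\[
\varphi(n)-\varphi(2n+1)\le(\eta/8)\log N.
\]
Adding independent noise cannot increase mutual information, so
\begin{align*}
I(X+Y;X+Y+S_{2n})&=H(X+Y+S_{2n})-H(S_{2n})\\
&=I(X;X+Y+S_{2n})+I(Y;Y+S_{2n})\\
&\ge\varphi(2n+1).
\end{align*}
Let $S,S'$ be copies of $S_n$, with $X,Y,S,S'$ independent. Then
\begin{equation}\label{eq:info}
\begin{split}
I(X;X+S\mid X+Y)&\le I(X,Y;X+S,Y+S'\mid X+Y)\\
&=\varphi(n)-I(X+Y;X+S,Y+S')\\
&\le\varphi(n)-\varphi(2n+1)\le(\eta/8)\log N.
\end{split}
\end{equation}

Let $\zeta$ be the law of $S$, and put
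\[
\psi(u)=\sum_z\sqrt{\zeta(z)\zeta(z+u)}=\psi(-u)\in[0,1].
\]
Let $X'$ be a conditionally independent copy of $X$ given $X+Y$. Fix a value of $X+Y$. Let $\mu$ be the conditional law of $X$, let $q=\mu*\zeta$, and let $I_\mu$ be the mutual information of $X$ and $X+S$ under this conditioning. By the inequalities of Cauchy--Schwarz and Jensen, the conditional mean of $\psi(X-X')$ is
\[
\sum_z\Bigl(\sum_a\mu(a)\sqrt{\zeta(z-a)}\Bigr)^2
\ge\Bigl(\sum_{z,a}\mu(a)\sqrt{\zeta(z-a)q(z)}\Bigr)^2\ge\exp(-I_\mu).
\]
Averaging, and using Jensen's inequality and~\eqref{eq:info}, we obtain $\E\,\psi(X-X')\ge N^{-\eta/8}$. Thus for large $N$,
\[
\Pr\left(\psi(X-X')\ge N^{-\eta/4}\right)\ge N^{-\eta/8}-N^{-\eta/4}\ge N^{-\eta}.
\]
For each value $z$ of $X+Y$, fix the most favourable value $a_z$ of $X'$. Then the set
\[
\cE=\left\{(a,b)\in\cA\times\cB:~\psi(a-a_{a+b})\ge N^{-\eta/4}\right\}
\]
has the required size.

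It remains to prove tameness. Let $f=\sqrt{\zeta*\zeta}$. Then $\sum_zf(z)^2=1$ and $f$ is supported on at most $N^{2nR}$ points, so $|\widehat f|^2\le N^{2nR}$. Every $u\in\cD$ has the form $u_1-u_2$ with $\psi(u_1),\psi(u_2)\ge N^{-\eta/4}$. The Cauchy--Schwarz inequality gives
\[
\sum_zf(z)f(z+u)\ge\psi(u_1)\psi(-u_2)\ge N^{-\eta/2}.
\]
Hence, for any probability measure $\nu$ on $\cD$,
\[
N^{-\eta/2}\le\int|\widehat f|^2|\widehat\nu|
\le\left(\int|\widehat f|^2|\widehat\nu|^{2\ell}\right)^{1/(2\ell)}
\le N^{nR/\ell}\nrm\nu.
\]
Any $\ell\ge\max\{2,\,2^{J+1}R/\eta\}$ is therefore admissible.
\end{proof}

\subsection{Valuations of elements of tame sets}
We start with the additive group. The proof is that of Chang~\cite{Chang}, adjusted to allow infinite places.

\begin{lem}\label{lem:Chang}
Let $\cD$ be an $(\ell,M)$-tame subset of the additive group $K$, and let $\cQ$ be a set of at most $n$ places. Then the vector $(\lfloor\ord_vu\rfloor)_{v\in\cQ}$ takes at most $M^2(6\ell^3)^n$ values for $u\in\cD\setminus\{0\}$.
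\end{lem}

\begin{proof}
Fix a place $v$. Let $f\ge0$ be finitely supported on $K\setminus\{0\}$, and let $f_j$ be its restriction to the elements with $\lfloor\ord_vu\rfloor=j$.

Assume first that all $j$ with $f_j\ne0$ are congruent modulo $2\ell+1$. Then in any solution of $u_1+\ldots+u_\ell=u_{\ell+1}+\ldots+u_{2\ell}$ in the support of $f$, the least value of $\lfloor\ord_vu_i\rfloor$ occurs at least twice. By H\"older's inequality,
\[
\nrm f^{2\ell}\le2\ell^2\sum_j\nrm{f_j}^2\,\nrm f^{2\ell-2}.
\]
Splitting a general $f$ into $2\ell+1\le3\ell$ such functions, we obtain
\[
\nrm f^2\le6\ell^3\sum_j\nrm{f_j}^2.
\]

Now let $\mu$ be uniform on $m$ nonzero elements of $\cD$ with distinct vectors. Applying the last inequality at each place of $\cQ$ in turn gives $M^{-2}\le\nrm\mu^2\le(6\ell^3)^n/m$.
\end{proof}

In the multiplicative group, we can pass to a large subset on which every valuation is either constant or varies with probability bounded away from zero. The separation of popular primes from rare ones also appears in~\cite{HRSZ,ABP}.

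\begin{lem}\label{lem:regular}
Let $\mu$ be a probability measure on an $(\ell,M)$-tame subset of the multiplicative group $K^*$, and let $\theta=(2\ell)^{-6}$. There are a subset $\cS$ of the support of $\mu$ with $\mu(\cS)\ge M^{-4}$, and integers $m_v$ and $g_v\ge0$, almost all zero, with the following properties. If $\gamma$ has the law $\nu=\mu(\,\cdot\mid\cS)$, then
\begin{itemize}
\item[(i)] $\E\,(\ord_v\gamma-m_v)^2\le2g_v^2$ for all $v$;
\item[(ii)] $\Pr(|\ord_v\gamma|>g_v-1)>\theta$ whenever $g_v\ge1$.
\end{itemize}
\end{lem}

\begin{proof}
Choose a nonempty subset $\cS$ of the support which maximises $\nrm{\mu1_\cS}/\mu(\cS)^{3/4}$. The maximum is at least $1/M$ and at most $\mu(\cS)^{1/4}$, so $\mu(\cS)\ge M^{-4}$. By maximality,
\begin{equation}\label{eq:max}
\nrm{\nu1_\cT}\le\nu(\cT)^{3/4}\nrm\nu,\qquad\cT\subseteq\cS.
\end{equation}

Fix $v$ and $m\in\Z$, and put $t(g)=\Pr(|\ord_v\gamma-m|>g)$ for $g\ge0$. Suppose that $\gamma_1\cdots\gamma_\ell=\gamma_{\ell+1}\cdots\gamma_{2\ell}$. If $|\ord_v\gamma_i-m|>2\ell g$ for some $i$, then $|\ord_v\gamma_j-m|>g$ for some $j\ne i$. Hence H\"older's inequality and~\eqref{eq:max} give
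\[
1\le\left(1-t(2\ell g)\right)^{3\ell/2}+4\ell^2\,t(2\ell g)^{3/4}\,t(g)^{3/4}.
\]
The first term on the right is at most $1-t(2\ell g)$, so $t(2\ell g)\le(2\ell)^8t(g)^3$. In particular,
\begin{equation}\label{eq:tail}
t(2\ell g)\le(2\ell)^{-4}t(g)\qquad\text{whenever } t(g)\le\theta.
\end{equation}

Let $g_v\ge0$ be the least integer such that $t(g_v)\le\theta$ for some choice $m=m_v$. Then~(ii) follows from minimality, on taking $m=0$.

If $g_v=0$, then~\eqref{eq:tail} gives $t(0)=0$, which is~(i). Otherwise it gives $t((2\ell)^jg_v)\le(2\ell)^{-4j-6}$ for all $j\ge0$, and so
\[
\E\,(\ord_v\gamma-m_v)^2\le g_v^2\Bigl(1+\sum_{j\ge0}(2\ell)^{2j+2}(2\ell)^{-4j-6}\Bigr)\le2g_v^2.
\qedhere
\]
\end{proof}

\subsection{Expanding subgraphs}
To {\it split\/} a vertex of a graph means to replace it by several copies and to distribute its edges among them. The following is a variant of the standard passage to a densest subgraph.

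\begin{lem}\label{lem:expander}
Let $0<\sigma\le R$, let $\lambda=\sigma/(10R)$ and let $N$ be sufficiently large. Consider a bipartite graph with $V\ge1$ vertices and $E$ edges, where $N^\sigma V\le E\le N^R$. By splitting vertices and passing to a subgraph, one can obtain a graph with nonempty vertex classes $\cP$ and $\cL$, and all degrees at least $N^{\sigma/2}$, whose uniformly random edge $(P,L)$ satisfies
\begin{equation}\label{eq:expand}
\Pr(P\in\cS,\ L\in\cT)\le4\left(\Pr(P\in\cS)\Pr(L\in\cT)\right)^{1/2+\lambda}
\end{equation}
for all $\cS\subseteq\cP$ and $\cT\subseteq\cL$.
\end{lem}

\begin{proof}
Split the vertices so that all degrees are at most $\lceil N^\sigma\rceil$ and each side has at most $2EN^{-\sigma}$ vertices. Let $E(\cP,\cL)$ denote the number of edges between $\cP$ and $\cL$, and choose nonempty $\cP,\cL$ maximising
\[
E(\cP,\cL)/(\card\cP\,\card\cL)^{1/2+\lambda}.
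\]
The maximum is at least $E/(2EN^{-\sigma})^{1+2\lambda}\ge N^{4\sigma/5}/2$. So the product of the average degrees of the two sides is at least $N^{8\sigma/5}/4$. As neither exceeds $2N^\sigma$, each is at least $N^{3\sigma/5}/8$.

Removing a vertex of degree $n$ from $\cP$ and using maximality, we get
\[
1-\frac n{E(\cP,\cL)}\le\left(1-\frac1{\card\cP}\right)^{1/2}\le1-\frac1{2\,\card\cP}.
\]
The same holds for $\cL$. Thus every degree is at least half of the average on its side. This gives the bound on the degrees. It also gives $\card\cS/\card\cP\le2\Pr(P\in\cS)$, and similarly for $\cT$. Finally, by maximality,
\[
\Pr(P\in\cS,\ L\in\cT)\le\left(\frac{\card\cS\,\card\cT}{\card\cP\,\card\cL}\right)^{1/2+\lambda},
\]
and~\eqref{eq:expand} follows.
\end{proof}

In such a graph, a function with few values on each neighbourhood has few values almost everywhere.

\begin{lem}\label{lem:few}
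Assume~\eqref{eq:expand}. Let $f$ be a function on $\cP$, let $M\ge1$, and let $\cF$ be a set of edges such that for each $L$, the function $f$ takes at most $M$ values on $\{P:(P,L)\in\cF\}$. Then for any $0<\delta<1$ there is a set $\cV$ with
\[
\card\cV\le(4M/\delta)^{1/\lambda}\qquad\text{and}\qquad
\Pr\left((P,L)\in\cF,\ f(P)\notin\cV\right)\le\delta.
\]
The same holds with the roles of $\cP$ and $\cL$ exchanged.
\end{lem}

\begin{proof}
For a value $z$, let $p_z=\Pr(f(P)=z)$, and let $q_z$ be the probability that $L$ is joined to $f^{-1}(z)$ by an edge of $\cF$. Then $\sum_zp_z=1$ and $\sum_zq_z\le M$. Take $\cV=\{z:p_z^\lambda\ge\delta/(4M)\}$. By~\eqref{eq:expand}, the probability in question is at most
\[
4\sum_{z\notin\cV}(p_zq_z)^{1/2+\lambda}\le\frac\delta M\sum_z(p_zq_z)^{1/2}\le\delta.
\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:kfold}}
We deduce the result from Theorem~\ref{thm:asym}. We may assume that $\cA$ is nonempty and $0\notin\cA$. Let $W$ be the maximum to be estimated. Since
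\[
\prod_{i=1}^{k-1}\frac{\card(\cA+i\cA)}{\card(i\cA)}=\frac{\card(k\cA)}N\le\frac WN,
\]
some set $\cB=i\cA$ with $1\le i<k$ satisfies
\[
\card(\cA+\cB)\le(W/N)^{1/(k-1)}\,\card\cB.
\]
In the same way, some $\cC=\cA^{(j)}$ with $1\le j<k$ satisfies $\card(\cA\cC)\le(W/N)^{1/(k-1)}\,\card\cC$. As $\card\cA\,\card\cB\,\card\cC\le N^{2k}$, Theorem~\ref{thm:asym} gives
\[
(W/N)^{1/(k-1)}\gg N^{1-2k\varepsilon}.
\]
Hence $W\gg N^{k-2k^2\varepsilon}$, and $\varepsilon>0$ is arbitrary.

\section{Proof of Theorem~\ref{thm:asym}}
We deduce the result from Theorem~\ref{thm:inc}.

\subsection{Selecting tame relations}
Let $N=\card\cA$, assume that $\varepsilon<1$, and put $R=1/\varepsilon$ and $\sigma=\varepsilon/2$. The left-hand side in Theorem~\ref{thm:asym} is at least $1$. So we may assume that $N$ is large and that $N\,\card\cB\,\card\cC\le N^R$. It then suffices to show that the inequalities
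\begin{equation}\label{eq:small}
\card(\cA+\cB)\le N^{1-\varepsilon}\,\card\cB\qquad\text{and}\qquad
\card(\cA\cC)\le N^{1-\varepsilon}\,\card\cC
\end{equation}
cannot both hold.

Let $\eta$ be given by Theorem~\ref{thm:inc}. Decreasing it if necessary, we assume that $\eta\le\varepsilon/8$. Let $\ell$ be given by Lemma~\ref{lem:tame}.

Applying that lemma to $\cA,\cC$ in $K^*$, we obtain $\cE_\times\subseteq\cA\times\cC$. Let $\cA_1$ consist of those $a\in\cA$ which are the first coordinate of at least $N^{-\eta}\,\card\cC/2$ pairs in $\cE_\times$. Then $\card\cA_1\ge N^{1-\eta}/2$. Applying the lemma to $\cA_1,\cB$ in $K$, we obtain $\cE_+\subseteq\cA_1\times\cB$. There are at least $N^{1-3\eta}\,\card\cB\,\card\cC/4$ triples $(a,b,c)$ with
\[
(a,b)\in\cE_+\qquad\text{and}\qquad(a,c)\in\cE_\times.
\]

\subsection{Concluding the proof}
Following Elekes~\cite{El}, we attach to each such triple the incident pair
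\[
P=(b,ac),\qquad L:\ y=c(a+b-x).
\]
The pair determines the triple. So these pairs form a configuration $\cI$ with
\[
N^{1-3\eta}\,\card\cB\,\card\cC/4\le\card\cI\le N^R.
\]

If two triples give the same line, then $a+b=a'+b'$, and the abscissae of their points differ by $a'-a$. If they give the same point, then $ac=a'c'$, and the ratio of their slopes is $a'/a$. Hence $\cD_+(\cI)$ and $\cD_\times(\cI)$ are $(\ell,N^\eta)$-tame.

However,~\eqref{eq:small} implies $V(\cI)\le2N^{1-\varepsilon}\,\card\cB\,\card\cC$. Thus $\card\cI\ge N^\sigma V(\cI)$ for large $N$, which contradicts Theorem~\ref{thm:inc}.

\section{Proof of Theorem~\ref{thm:inc}}

\subsection{Preliminaries}
Suppose that $\card\cI\ge N^\sigma V(\cI)$. We view $\cI$ as a bipartite graph and let $\cG$ be the graph given by Lemma~\ref{lem:expander}.

We continue to call the vertices of $\cG$ points and lines, although several of them may be copies of the same point or line. Distinct neighbours of a line still have distinct abscissae, and distinct neighbours of a point have distinct slopes.

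In this section, the constants in the exponents of $M^{O(1)}$ and $N^{O(\eta)}$ depend {\it only on $\sigma$ and $R$\/}. We take $\eta$ sufficiently small in terms of $\sigma$ and $R$. All dependence on $\ell$ and $d$ is absorbed by taking $N$ large.

\subsection{Raising the modulus}
Fix a finite set of places $\cQ$ and use the notation of Section~\ref{sec:cells}.

\begin{lem}\label{lem:local}
Let $144^d\le M\le N^{\sigma/6}$ and $\va,\vb,\vc\in\Z^\cQ$. Assume that for distinct points $P,P'$ of $\cG$ with a common neighbour, the vector $\lfloor\ord(x(P)-x(P'))\rfloor$ belongs to a fixed set $\cT\subseteq\Z^\cQ$ with $\card\cT\le M$.

Let $\cP_*$ be a set of points, at each of which a proportion at least $1/M$ of the neighbours satisfy $\ord s(L)\ge\va$, and a proportion at least $1/M$ satisfy $\ord s(L)\le\vb$. Let $\cF$ be the set of edges with $P\in\cP_*$ and $\ord s(L)\ge\vc$.

Then there is a set of lines $\cL_0$ with
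\[
\Pr\left((P,L)\in\cF,\ L\in\cL_0\right)\le1/M,
\]
and a partition of the remaining lines into $M^{O(1)}$ classes, such that the slopes $s,\tilde s$ of any two lines in the same class satisfy
\[
\ord(s-\tilde s)\ge\va-\vb+\vc-3\vi.
\]
\end{lem}

\begin{proof}
Fix $\vt\in\cT$. We call an edge $(P,L)$ {\it $\vt$-rich\/} if a proportion at least $M^{-4}$ of the neighbours $P'$ of $L$ satisfy
\[
\ord(x(P)-x(P'))\ge\vt-\vi.
\]
We apply Lemma~\ref{lem:few} four times, always with $\delta=M^{-4}$.

By~(C2) and double counting, $[x(P)]_\vt$ takes at most $144^dM^4\le M^5$ values on the $\vt$-rich edges at any line. So there is a set of points $\cP_1$, on which $[x]_\vt$ takes $M^{O(1)}$ values, with
\[
\Pr\left((P,L)\text{ is $\vt$-rich},\ P\notin\cP_1\right)\le M^{-4}.
\]

Along a line $L$, the differences of $y$ are $s(L)$ times the differences of $x$. Hence, by~(C1) and~(C2), if $\ord s(L)\ge\va$ then $[y]_{\vt+\va}$ takes $M^{O(1)}$ values on the neighbours of $L$ in $\cP_1$. So there is a set $\cP_2$, on which $[y]_{\vt+\va}$ takes $M^{O(1)}$ values, with
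\[
\Pr\left(P\in\cP_1\setminus\cP_2,\ \ord s(L)\ge\va\right)\le M^{-4}.
\]
By the assumption on $\cP_*$, this implies
\[
\Pr\left(P\in\cP_*\cap(\cP_1\setminus\cP_2)\right)\le M^{-3}.
\]

Next, we return from $y$ to $x$ along the lines with $\ord s(L)\le\vb$. The same argument gives a set $\cP_3$, on which $[x]_{\vt+\va-\vb}$ takes $M^{O(1)}$ values, with
\[
\Pr\left(P\in\cP_*\cap(\cP_2\setminus\cP_3)\right)\le M^{-3}.
\]

Lastly, the lines with $\ord s(L)\ge\vc$ give a set $\cP_4$, on which $[y]_{\vt+\va-\vb+\vc}$ takes $M^{O(1)}$ values, with
\[
\Pr\left(P\in\cP_3\setminus\cP_4,\ \ord s(L)\ge\vc\right)\le M^{-4}.
\]

Put $\cP(\vt)=\cP_3\cap\cP_4$. The $\vt$-rich edges of $\cF$ with $P\notin\cP(\vt)$ have total probability at most $4M^{-3}$. We delete them from $\cF$, for every $\vt\in\cT$, and call the remaining set $\cF'$. Let $\cL_0$ consist of the lines at which the proportion of edges in $\cF'$ is less than $M^{-2}$. Then
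\[
\Pr\left((P,L)\in\cF,\ L\in\cL_0\right)\le5M^{-2}\le1/M.
\]

Let $L\notin\cL_0$ and choose $P$ with $(P,L)\in\cF'$. The degree of $L$ is at least $M^3$. Hence, for some $\vt\in\cT$, a proportion at least $(M^{-2}-M^{-3})/M\ge M^{-4}$ of its neighbours $P'$ satisfy
\[
(P',L)\in\cF'\qquad\text{and}\qquad\lfloor\ord(x(P)-x(P'))\rfloor=\vt.
\]
Choose one such $P'$. These same neighbours show that both $(P,L)$ and $(P',L)$ are $\vt$-rich. Therefore $P,P'\in\cP(\vt)$.

We define the class of $L$ by the following data: the vector $\vt$, the cells of $x(P)$ and $x(P')$ of level $\vt+\va-\vb$, and the cells of $y(P)$ and $y(P')$ of level $\vt+\va-\vb+\vc$. There are $M^{O(1)}$ classes.

Take two lines in one class, with slopes $s,\tilde s$, and let $\Delta,\tilde\Delta$ be the corresponding values of $x(P)-x(P')$. We have $\ord s\ge\vc$ and $\ord\tilde\Delta\le\vt+\vi$. By~(C1),
\begin{align*}
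\ord(\Delta-\tilde\Delta)&\ge\vt+\va-\vb-\vi,\\
\ord(s\Delta-\tilde s\tilde\Delta)&\ge\vt+\va-\vb+\vc-\vi.
\end{align*}
The result now follows from the identity
\[
(s-\tilde s)\tilde\Delta=(s\Delta-\tilde s\tilde\Delta)-s(\Delta-\tilde\Delta).\qedhere
\]
\end{proof}

\subsection{Choice of the places}
Let $P$ be the point of a uniformly random edge of $\cG$, and let $L_1,L_2$ be independent uniform neighbours of $P$. Each of $(P,L_1)$ and $(P,L_2)$ is then a uniformly random edge. Let $\mu$ be the law of
\[
\gamma=s(L_1)/s(L_2).
\]
It is invariant under inversion and is supported on at most $N^{2R}$ elements of $\cD_\times(\cI)$. By the bound on the degrees,
\begin{equation}\label{eq:atom}
\mu(\{z\})\le N^{-\sigma/2}\qquad\text{for every } z\in K^*.
\end{equation}

Let $\cS,\nu,\theta,m_v,g_v$ be given by Lemma~\ref{lem:regular}, so that $\mu(\cS)\ge N^{-4\eta}$. If all $g_v$ were zero, the ratios of elements of $\cS$ would be roots of unity in $K$. Then $\card\cS=O(1)$, contrary to~\eqref{eq:atom}. So we can define $\pi$ and $u_v$ by~\eqref{eq:pi}.

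Replacing $\cS$ by $\cS^{-1}$ and $m_v$ by $-m_v$ if necessary, we may assume by Lemma~\ref{lem:regular}(ii) that
\begin{equation}\label{eq:sign}
\sum_v\pi(v)\,\nu\left(\{\gamma:\ord_v\gamma>g_v-1\}\right)\ge\theta/2.
\end{equation}

Put $\Lambda=64/\theta$ and $n=\lfloor\tau\log N\rfloor$, where $\tau>0$ is so small in terms of $\ell$ and $\eta$ that
\begin{equation}\label{eq:n}
(6\ell^3)^n\le N^\eta\qquad\text{and}\qquad2^{(8\sqrt\Lambda+4)n}\le N^\eta.
\end{equation}
Then fix $0<\delta<1$, depending only on $\tau$, $\theta$ and $R$, such that for large $N$
\begin{equation}\label{eq:delta}
2^n\delta^{\theta n/4}\le N^{-5R}.
\end{equation}

Let $v_1,\ldots,v_n$ be independent random places with the law $\pi$. We consider three conditions on $\gamma\in\cS$:
\begin{itemize}
\item[(a)] $\sum_v\pi(v)u_v(\gamma)^2\le\Lambda$;
\item[(b)] $\sum_{i=1}^nu_{v_i}(\gamma)^2\le\Lambda n$;
\item[(c)] $\ord_{v_i}\gamma>g_{v_i}-1$ for at least $\theta n/4$ indices $i$.
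\end{itemize}
Let $\cU$ be the set of $\gamma\in\cS$ satisfying~(a), and $\cU_0$ the set of those satisfying all three conditions.

Suppose that $\gamma$ is drawn from $\nu$, independently of the places. By Lemma~\ref{lem:regular}(i) and Markov's inequality, each of~(a) and~(b) fails with probability at most $2/\Lambda=\theta/32$. By~\eqref{eq:sign}, condition~(c) holds with probability at least $\theta/4$. Hence $\E\,\nu(\cU_0)\ge3\theta/16$.

For $\gamma,\gamma'\in\cU$, we say that $\gamma$ is {\it close\/} to $\gamma'$ if it agrees with $\gamma'$, in the sense of~\eqref{eq:agree}, on a set of places of $\pi$-measure at least $\delta$. If $\gamma$ is not close to $\gamma'$, the probability that it agrees with $\gamma'$ at $v_i$ for at least $\theta n/4$ indices is at most $2^n\delta^{\theta n/4}$. There are at most $N^{4R}$ pairs. So by~\eqref{eq:delta}, the following holds with probability at least $1-N^{-R}$:
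\begin{itemize}
\item[(d)] if $\gamma\in\cU$ agrees with $\gamma'\in\cU$ at $v_i$ for at least $\theta n/4$ indices $i$, then $\gamma$ is close to $\gamma'$.
\end{itemize}

We now fix $v_1,\ldots,v_n$ such that~(d) holds and $\nu(\cU_0)\ge\theta/8$, and we put $\cQ=\{v_1,\ldots,v_n\}$. For large $N$,
\begin{equation}\label{eq:U0}
\mu(\cU_0)\ge N^{-5\eta}.
\end{equation}

\subsection{Fixing the sizes of the slopes}
For $v\in\cQ$, let
\[
q_v=\lceil g_v/8\rceil\qquad\text{and}\qquad r_v=q_v-1+\iota_v\le g_v/8+\iota_v.
\]
We partition $K^*$ into {\it boxes\/} according to the indices $j_v=\lfloor\ord_v(s)/q_v\rfloor$, $v\in\cQ$. On a box we have $q_vj_v\le\ord_vs\le q_vj_v+r_v$.

Let $s$ lie in a given box and let $\gamma\in\cU_0$. The index of $\gamma^{\pm1}s$ at $v$ differs from $\lfloor j_v\pm m_v/q_v\rfloor$ by at most $8|u_v(\gamma)|+2$. By~(b), these bounds add up over $v_1,\ldots,v_n$ to at most $(8\sqrt\Lambda+2)n$. There are at most $2^{(A+2)n}$ vectors in $\Z^n$ whose coordinates have absolute values summing to at most $An$. Hence, by~\eqref{eq:n}, for either choice of sign,
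\begin{equation}\label{eq:boxes}
\gamma^{\pm1}s\ \text{ lies in one of at most $N^\eta$ boxes},
\end{equation}
and this list of boxes depends only on the sign and on the box of $s$.

Call an edge $(P,L)$ {\it common\/} if the box of $s(L)$ contains the slopes of a proportion at least $N^{-7\eta}$ of the neighbours of $P$. Conditioning on $(P,L_2)$ and using~\eqref{eq:boxes}, we get
\[
\Pr\left(\gamma\in\cU_0,\ (P,L_1)\text{ is not common}\right)\le N^{-6\eta}.
\]

The common edges at any point involve at most $N^{7\eta}$ boxes. We apply Lemma~\ref{lem:few} with $\delta=N^{-6\eta}$, exchanging the roles of points and lines. It gives a family of $N^{O(\eta)}$ boxes such that the common edges with slopes outside these boxes have probability at most $N^{-6\eta}$.

By~\eqref{eq:U0}, there is therefore a box $\cB_1$ such that the event $\gamma\in\cU_0$, $s(L_1)\in\cB_1$ has probability at least $N^{-O(\eta)}$. Using~\eqref{eq:boxes} once more, we find a box $\cB_2$ such that the event
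\[
\Omega=\{\gamma\in\cU_0,\ s(L_1)\in\cB_1,\ s(L_2)\in\cB_2\}
\]
has probability at least $N^{-O(\eta)}$.

Choose $M$ with
\[
N^{3\eta}\le M\le N^{O(\eta)}\qquad\text{and}\qquad\Pr(\Omega)\ge5/M.
\]
Write $\vr=(r_v)_{v\in\cQ}$, and choose $\va,\vb\in\Z^\cQ$ such that
\begin{equation}\label{eq:ab}
\va\le\ord s\le\va+\vr\ \text{ on }\cB_1,\qquad
\vb-\vr\le\ord s\le\vb\ \text{ on }\cB_2.
\end{equation}

\subsection{Concluding the proof}
Let $\cP_*$ be the set of points at which each of $\cB_1$ and $\cB_2$ contains the slopes of a proportion at least $1/M$ of the neighbours. Then
\[
\Pr(\Omega\text{ and }P\notin\cP_*)\le2/M.
\]

By Lemma~\ref{lem:Chang} and~\eqref{eq:n}, there is a set $\cT$ as in Lemma~\ref{lem:local} with $\card\cT\le N^{3\eta}\le M$. We also have $144^d\le M\le N^{\sigma/6}$, since $\eta$ is small and $N$ is large.

We apply Lemma~\ref{lem:local} twice: with $\vc=\va$ for the edge $(P,L_1)$, and with $\vc=\vb-\vr$ for the edge $(P,L_2)$. Removing from $\Omega$ the outcomes with $P\notin\cP_*$ and the two exceptional events leaves probability at least $1/M$. We then fix the classes of $L_1$ and $L_2$ in their respective partitions. This gives an event $\Omega'\subseteq\Omega$ of probability at least $M^{-O(1)}$. By~\eqref{eq:atom}, the number of values of $\gamma$ on $\Omega'$ is at least
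\begin{equation}\label{eq:many}
N^{\sigma/2-O(\eta)}\ge N^{\sigma/4}.
\end{equation}

Fix one outcome in $\Omega'$, with slopes $\tilde s_1,\tilde s_2$ and ratio $\gamma'$. Take any other outcome in $\Omega'$, with slopes $s_1,s_2$ and ratio $\gamma$. Write
\[
\gamma/\gamma'=(1+\alpha_1)(1+\alpha_2),\qquad
\alpha_1=s_1/\tilde s_1-1,\quad\alpha_2=\tilde s_2/s_2-1.
\]
By Lemma~\ref{lem:local} and~\eqref{eq:ab},
\[
\ord\alpha_1,\ \ord\alpha_2\ \ge\ \va-\vb-\vr-3\vi.
\]

Let $v=v_i$ be one of the places supplied by condition~(c) for $\gamma'$. Using~\eqref{eq:ab} again, we have
\[
g_v-\iota_v\le\ord_v\gamma'\le a_v-b_v+2r_v.
\]
Consequently,
\[
\ord_v\alpha_1,\ \ord_v\alpha_2\ \ge\ g_v-3r_v-4\iota_v\ \ge\ t,
\qquad\text{where } t=5g_v/8-7\iota_v.
\]
If $v$ is finite, then $t>0$ and so $\ord_v(\gamma/\gamma'-1)\ge t$. If $v$ is infinite, then $t\ge-7$ and so
\[
|\phi_v(\gamma/\gamma'-1)|\le2e^{-t}+e^{-2t}\le e^{8-t}.
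\]
In both cases~\eqref{eq:agree} holds.

Thus $\gamma$ agrees with $\gamma'$ at $v_i$ for at least $\theta n/4$ indices $i$, and by~(d) it is close to $\gamma'$. By Lemma~\ref{lem:close}, the number of such $\gamma$ is bounded in terms of $d$, $\Lambda$ and $\delta$, none of which depends on $N$. This contradicts~\eqref{eq:many} for large $N$, and Theorem~\ref{thm:inc} is proved.

\section{Concluding remarks}

\subsection{Tightness of the bounds}\label{sec:tight}
Both sets in Theorem~\ref{thm:kfold} have at most $N^k$ elements, so the exponent is optimal. The loss of $\varepsilon$ cannot be removed altogether, since for $\cA=\{1,\ldots,N\}$ both have $o(N^k)$ elements. The same applies to Corollary~\ref{cor:ABC}, even for $\cA=\cB=\cC\subseteq\Q$, by~\cite{RRSS}. The constructions of~\cite{BSSZ,RSW} show that the implied constants must depend on $d$.

In Theorem~\ref{thm:asym}, some dependence on $\card\cB$ and $\card\cC$ is necessary. For a fixed $\cA$, the sizes of $\cB=j\cA$ and $\cC=\cA^{(j)}$ are polynomials in $j$ for large $j$, so both ratios on the left-hand side tend to $1$.

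Finally, an example of Balog and Wooley~\cite{BW} shows that the exponent $2$ cannot be reached by splitting $\cA$ into a set of small additive energy and a set of small multiplicative energy.

\subsection{Open questions}
Our implied constants depend on the exceptional sets and error terms in Lemma~\ref{lem:Vojta}, and we have not made them explicit. It would be interesting to know whether~\eqref{eq:ES} remains true in fields of degree $o(\log N)$, which would match~\cite{BSSZ}.

Vojta's inequality enters the proof only through Lemma~\ref{lem:close}. In view of~\eqref{eq:many}, a bound $N^{o(1)}$ in that lemma, for sets $\cU$ of size $N^{O(1)}$, would be enough for all our results. We do not know an elementary proof of this weaker bound.

\end{document}
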